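# Graphs of bounded degree that are indistinguishable but far from being isomorphic

Claude

*Autonomous unpublished manuscript*

**Abstract.** The query complexity of testing graph isomorphism is a basic open problem in the bounded-degree model. The known lower bounds are roughly $n^{1/2}$ if one of the two graphs is fixed and $n^{2/3}$ if both are inputs.

We show that a linear number of queries is necessary in both cases. We give a deterministic construction of pairs of graphs of degree at most $3$, one Hamiltonian and the other far from being Hamiltonian, whose randomly labelled copies are perfectly indistinguishable with $\delta n$ queries, for a constant $\delta>0$. For larger constant degree, there are indistinguishable pairs that share an arbitrarily small fraction of their edges under every bijection.

We then prove that hardness of this kind requires local symmetry. Every property of properly edge-coloured graphs, or of locally rigid graphs, that has at most $2^h$ members of order $n$, where $h\ge1$, is testable with $\tilde O(\sqrt{nh})$ queries. In particular, isomorphism to any fixed such graph is testable with $\tilde O(\sqrt n)$ queries.

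## 1 Introduction

Two graphs are *isomorphic* if some bijection between their vertex sets preserves adjacency and non-adjacency. For graphs of bounded degree, isomorphism can be decided in polynomial time (Luks, 1982). This paper asks how much of a graph must be read to solve a much weaker task: telling isomorphic graphs from graphs that are *far* from being isomorphic, in the sense that they differ in a linear number of edges under every bijection.

**Motivation.** Adler and Köhler (2022) constructed explicit graphs of bounded degree that are far from being Hamiltonian, although every piece of small linear size occurs in some Hamiltonian graph. They proposed such constructions as a route to understanding which properties are testable. They also noted that their argument applies only to testers with one-sided error. Indeed, the Hamiltonian graph may depend on the piece, and nothing is said about how often the piece occurs in it.

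We ask for a *single* Hamiltonian graph in which all pieces occur with exactly the right frequencies. Call two graphs *$K$-indistinguishable* if, after a random relabelling of the vertices, any $K$ adjacency lists have the same joint distribution in both graphs. We prove the following (cf. Theorems 4.1 and 5.1).

*There are $\delta,\epsilon>0$ and an explicit sequence of pairs $(G,H)$ of graphs of degree at most $3$ and increasing order $n$, such that $G$ and $H$ are $\delta n$-indistinguishable, $G$ is Hamiltonian, and $H$ is $\epsilon$-far from being Hamiltonian.*

*For every $\gamma>0$ there are $d$, $\delta>0$ and arbitrarily large $\delta n$-indistinguishable $d$-regular graphs between which no bijection preserves more than a $\gamma$-fraction of the edges.*

Both constructions combine the symmetric encoding of linear equations due to Cai, Fürer and Immerman (1992) with the use of locally satisfiable systems due to Bogdanov, Obata and Trevisan (2002). O'Donnell, Wright, Wu and Zhou (2014) used such an encoding to obtain graphs that are hard for sum-of-squares proofs and differ in a $10^{-14}$-fraction of their edges. Atserias and Dawar (2019) gave related gap constructions for counting logic. Non-isomorphic graphs with equal counts of all subgraphs up to linear size go back to Nýdl (1992).

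**Property testing.** In the bounded-degree model (Goldreich and Ron, 2002), a tester queries adjacency lists and must distinguish graphs with a property from graphs that are far from it. Hamiltonicity requires $\Omega(n)$ queries (Yoshida and Ito, 2010; Goldreich, 2020). Isomorphism is testable with constantly many queries on hyperfinite classes (Newman and Sohler, 2013).

For graphs with components of polylogarithmic size, Goldreich (2019) showed that testing isomorphism has complexity $\tilde\Theta(n^{1/2})$ when one graph is fixed and $\tilde\Theta(n^{2/3})$ when both are inputs. Goldreich and Tauber (2023) obtained $\tilde\Theta(n^{1/2})$ for almost all fixed regular graphs. Goldreich (2021) highlights two open problems for this model: characterising the testable properties, and determining the complexity of isomorphism. We settle the second (cf. Corollary 7.1).

*Isomorphism is not testable with $o(n)$ queries in the bounded-degree model, even if one graph is fixed and the degree bound is $3$.*

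For strings, a property with at most $2^h$ members is testable with $O(h/\epsilon)$ queries, by the learning argument of Goldreich, Goldwasser and Ron (1998). Our lower bound shows that no such principle holds for graphs of bounded degree, since a single isomorphism type can be maximally hard. The hard graphs have many vertices with locally interchangeable neighbours. Our last result restores the principle when this is excluded (cf. Theorem 6.1 and Corollary 7.2).

*Every property of locally rigid graphs of bounded degree with at most $2^h$ isomorphism types of order $n$, where $h\ge1$, is testable with $\tilde O(\sqrt{nh})$ queries.*

Nothing is assumed about expansion, diameter or component sizes. Thus every such property with at most $2^{n/(\log n)^C}$ members, for a suitable constant $C$, has a sublinear tester. Our two bounds parallel the dichotomy for constraint satisfaction, where linear equations are the only obstacle to sublinear testing (Fei, 2026; Yoshida, 2026). We do not obtain a full characterisation of testability.

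**Structure of the paper.** Section 2 fixes notation. Section 3 introduces indistinguishability and gives the explicit construction, which is analysed in Section 4. Section 5 achieves almost maximal distance. Section 6 contains the algorithm, and Section 7 derives the consequences for property testing.

## 2 Preliminaries

We write $[n]:=\{1,\dots,n\}$ and $t_+:=\max(t,0)$. Graphs are finite and simple, and $\mathcal C_d$ is the class of graphs of degree at most $d$. Two graphs in $\mathcal C_d$ of order $n$ are *$\epsilon$-close* if at most $\epsilon dn$ edge insertions and deletions make them isomorphic, and *$\epsilon$-far* otherwise. A graph is $\epsilon$-far from a class if it is $\epsilon$-far from all members of the same order.

A *query* $(v,i)$ to a graph on $[n]$ returns the $i$-th neighbour of $v$, or $\bot$ if there is none. In our lower bounds, neighbours are listed in increasing order. A family of objects is *explicit* if its members can be constructed deterministically in time polynomial in their size.

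Besides the standard inequalities of Azuma, Chernoff, Hoeffding, McDiarmid and Pinsker, we use the existence of good quantum LDPC codes.

**Theorem 2.1** (Panteleev and Kalachev, 2022; Leverrier and Zémor, 2022)**.** *There are constants $w,\mu_0>0$ and an explicit family of pairs of matrices $M_0,M_1$ over $\mathbb F_2$, both with $m_0$ columns, where $m_0\to\infty$, with the following properties.*

1. *Every row and every column has at most $w$ ones.*
2. *$M_1M_0^T=0$ and $\ker M_1\ne\operatorname{im}M_0^T$.*
3. *Every vector in $\ker M_1\setminus\operatorname{im}M_0^T$ or in $\ker M_0\setminus\operatorname{im}M_1^T$ has more than $\mu_0m_0$ ones.*

## 3 Indistinguishability and linear equations

This section gives a criterion for indistinguishability and describes the explicit graphs to which we apply it.

**Definition 3.1** (Indistinguishability)**.** Let $\pi$ be a uniformly random permutation of $[n]$. Graphs $G,H$ on $[n]$ are *$K$-indistinguishable* if, for every $S\subseteq[n]$ with $|S|\le K$, the adjacency lists of the vertices in $S$ have the same joint distribution in $\pi G$ and in $\pi H$.

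Such graphs contain the same number of induced copies of every graph of order at most $K$. If moreover $G,H\in\mathcal C_d$ and $G$ is Hamiltonian, then $H$ is $K/((d+1)n)$-locally Hamiltonian in the sense of Adler and Köhler (2022).

**Lemma 3.2.** *If $G$ and $H$ are $K$-indistinguishable, then every randomised algorithm making at most $K$ queries accepts $\pi G$ and $\pi H$ with the same probability.*

*Proof.* Fix the random bits of the algorithm. Whether a given leaf of the resulting decision tree is reached depends on at most $K$ fixed adjacency lists. Hence every leaf is reached with the same probability on both inputs. ∎

**Lemma 3.3.** *Let $\Gamma$ be a finite abelian group, let $Z$ be a subgroup of $\Gamma^m$, and let $b\in\Gamma^m$. Let $G(\beta)$, for $\beta\in\Gamma^m$, be graphs on a common vertex set. Assume the following.*

1. *$G(\beta)\cong G(\beta+z)$ for all $\beta\in\Gamma^m$ and $z\in Z$.*
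2. *The adjacency list of each vertex depends on at most $r$ coordinates of $\beta$.*
3. *On every set of at most $K$ coordinates, $b$ agrees with some element of $Z$.*

*Then $G(0)$ and $G(b)$ are $K/r$-indistinguishable.*

*Proof.* Let $z\in Z$ be uniform and independent of $\pi$. By (1), the graphs $\pi G(z)$ and $\pi G(b+z)$ are distributed as $\pi G(0)$ and $\pi G(b)$, respectively. Fix $\pi$ and a set $S$ of at most $K/r$ vertices. The adjacency lists of $\pi^{-1}(S)$ depend on a set $J$ of at most $K$ coordinates. Choose $z_0\in Z$ that agrees with $b$ on $J$. Then $(b+z)|_J=(z_0+z)|_J$, which is distributed as $z|_J$. ∎

### 3.1 Construction

We start from a system of equations, obtained as in Dinur et al. (2021) and Hopkins and Lin (2022).

**Lemma 3.4.** *There are constants $\Delta,\mu>0$ and an explicit family of systems $Ax=b$ over $\mathbb F_2$ of the form*
$$x_{v(j,1)}+x_{v(j,2)}+x_{v(j,3)}=b_j\qquad(j\in[m]),$$
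*with $m\to\infty$, such that every variable occurs at most $\Delta$ times, every set of at most $\mu m$ equations is satisfiable, and every assignment violates more than $\mu m$ equations. A variable may be repeated within an equation.*

*Proof.* Take $M_0,M_1$ from Theorem 2.1 with $m_0\ge1/\mu_0$. Compute $b'\in\ker M_1\setminus\operatorname{im}M_0^T$ and consider the system $M_0^Tx=b'$. Every vector $b'+M_0^Tx$ lies in $\ker M_1\setminus\operatorname{im}M_0^T$, so every assignment violates more than $\mu_0m_0$ equations.

An unsatisfiable subsystem contains the support of some $y\in\ker M_0$ with $\langle y,b'\rangle=1$. Since $M_1b'=0$, we have $y\notin\operatorname{im}M_1^T$. So the subsystem has more than $\mu_0m_0$ equations.

In particular, equations without variables read $0=0$, and we delete them. Replace every other equation $x_1+\dots+x_r=c$ by
$$y_{i-1}+x_i+y_i=0\quad(1\le i<r),\qquad y_{r-1}+x_r+y_0=c,$$
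with new variables $y_0,\dots,y_{r-1}$. These equations can be solved for the $y_i$ exactly when the old equation holds. As $m\le wm_0$, we may take $\mu:=\mu_0/w$ and $\Delta:=\max(w,2)$. ∎

We use two gadgets. A *block* has vertices $s,l_0,l_1,r_0,r_1,t$ and eight edges, called *tracks*:
$$(s,l_a),\qquad(l_a,r_c),\qquad(r_c,t)\qquad(a,c\in\mathbb F_2).$$
The *left side* of the block consists of the two tracks at $s$, and $(s,l_a)$ is its *track $a$*. The *right side* consists of the two tracks at $t$, and $(r_c,t)$ is its *track $c$*. The other four tracks are the *middle tracks*.

To *link* two tracks, subdivide one by $u_1,\dots,u_6$ and the other by $u'_1,\dots,u'_6$, both numbered in the direction from $s$ to $t$. Then add the edges
$$u_1u'_3,\qquad u_3u'_1,\qquad u_4u'_6,\qquad u_6u'_4 .$$
This is the cover-testing gadget of Garey and Johnson (1979).

**Definition 3.5.** Fix a system as in Lemma 3.4. For $\beta\in\mathbb F_2^m$, the graph $G(\beta)$ is built as follows.

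- For $j\in[m]$ and $i\in\{2,3\}$ take a block $B_j^i$. Its left side belongs to the variable $v(j,1)$, and its right side belongs to $v(j,i)$.
- Order the blocks cyclically. Join the vertex $t$ of each block to the vertex $s$ of the next through a new vertex of degree $2$, called a *connector*.
- For each variable, order its sides cyclically. For every side $o$ with successor $o'$ and every $a\in\mathbb F_2$, link track $a$ of $o$ with track $a+1$ of $o'$. On each track, place the link to the predecessor before the link to the successor.
- For all $j,a,c$, link $(l_a,r_c)$ in $B_j^2$ with $(l_a,r_{a+c+\beta_j+1})$ in $B_j^3$.

**Remark 3.6.** The graph $G(\beta)$ has degree at most $3$ and order $n=2m(6+1+48+24)=158m$. Its vertex set does not depend on $\beta$, and each adjacency list depends on at most one coordinate of $\beta$.

## 4 The two graphs are indistinguishable but far apart

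Our aim here is the following theorem.

**Theorem 4.1.** *There are constants $\delta,\epsilon>0$ such that, for every system from Lemma 3.4, the graphs $G(0)$ and $G(b)$ are $\delta n$-indistinguishable, $G(0)$ is Hamiltonian, and $G(b)$ is $\epsilon$-far from being Hamiltonian.*

We first recall how a Hamiltonian cycle passes through a link. On each of its two tracks, a link has two *outer edges*, which join it to the rest of the graph.

**Lemma 4.2.** *Let $C$ be a Hamiltonian cycle of a graph in which the twelve vertices of a link have the same neighbours as in $G(\beta)$. On each of the two tracks, $C$ contains both outer edges or neither. On at least one track it contains both.*

*Proof.* The vertices of degree $2$ force $C$ to contain the paths $u_1u_2u_3$, $u_4u_5u_6$ and their primed versions.

If $C$ contains both $u_3u_4$ and $u'_3u'_4$, then it contains none of the four added edges, so it contains all four outer edges. If it contains neither, then it contains $u_3u'_1$ and $u'_3u_1$. These close a $6$-cycle, which is impossible.

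If $C$ contains only $u'_3u'_4$, then it contains $u_3u'_1$ and $u_4u'_6$, and hence the path
$$u_1u_2u_3u'_1u'_2u'_3u'_4u'_5u'_6u_4u_5u_6.\tag{1}$$
The outer edges in $C$ are then exactly those at $u_1$ and $u_6$. The remaining case is symmetric. ∎

*Proof of Theorem 4.1.* **Indistinguishability.** Let $x$ be an assignment. In every block $B_j^i$, add $x_{v(j,1)}$ to the indices of $l_0,l_1$ and $x_{v(j,i)}$ to the indices of $r_0,r_1$. Move the subdivision vertices with their tracks. This preserves the links between sides of the same variable.

In $G(\beta)$, the tracks $(l_a,r_c)$ of $B_j^2$ and $(l_a,r_{c'})$ of $B_j^3$ are linked exactly when $a+c+c'=\beta_j+1$. Our map adds $(Ax)_j$ to this sum, so it is an isomorphism from $G(\beta)$ to $G(\beta+Ax)$. Lemma 3.3, with $Z=\operatorname{im}A$ and $r=1$, gives the claim with $\delta:=\mu/158$.

**Hamiltonicity of $G(0)$.** Traverse each block along $s,l_0,r_1,l_1,r_0,t$. The unused tracks are $(l_0,r_0)$ and track $1$ of each side. For $\beta=0$, no two of these are linked. If both tracks of a link are used, pass straight through on both. Otherwise cover the link by the path (1) or its symmetric version. Together with the connectors, this gives a Hamiltonian cycle.

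**Distance of $G(b)$.** Suppose that modifying $f$ edges of $G(b)$ creates a Hamiltonian cycle $C$. Call equation $j$ *touched* if a modified edge has an end in $B_j^2$ or $B_j^3$, including their subdivision vertices and adjacent connectors. At most $4f$ equations are touched. Call a variable *good* if it occurs in no touched equation. All but at most $12\Delta f$ equations contain only good variables.

Consider a side of a good variable. By Lemma 4.2, each of its tracks is either *used* or *unused*, meaning that $C$ contains all or none of its edges outside links. Since $C$ passes through the adjacent connector, exactly one of the two tracks is used. Call its index the *value* of the side. If a side had value $a+1$ and its successor had value $a$, then two unused tracks would be linked, contrary to Lemma 4.2. So all sides of a good variable have the same value, which we assign to the variable. Assign the other variables arbitrarily.

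Now let the three variables of equation $j$ be good, with values $a,c,c'$. Lemma 4.2 also applies to the middle tracks of its blocks. In $B_j^2$ the track $(r_{c+1},t)$ is unused, so both middle tracks at $r_{c+1}$ are used. Thus $(s,l_a)$ and $(l_a,r_{c+1})$ are used, and $(l_a,r_c)$ is unused. Likewise $(l_a,r_{c'})$ is unused in $B_j^3$. These two tracks cannot be linked, so $a+c+c'=b_j$.

The assignment therefore violates at most $12\Delta f$ equations, which gives $f>\mu m/(12\Delta)$. Since $3n=474m$, we can take $\epsilon:=\mu/(6000\Delta)$. ∎

## 5 Ensuring almost maximal distance

Any two graphs in $\mathcal C_d$ of the same order are $1$-close. We show that indistinguishable graphs can come arbitrarily near to this limit.

**Theorem 5.1.** *For every $\gamma\in(0,1)$ there are $d\in\mathbb N$ and $\delta>0$ such that, for infinitely many $n$, there are two $\delta n$-indistinguishable $d$-regular graphs of order $n$ between which no bijection preserves more than $\gamma dn/2$ edges. In particular, they are $\epsilon$-far for every $\epsilon<1-\gamma$.*

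This construction is probabilistic. It adapts the graphs used by Bhaskara et al. (2012) for the densest subgraph problem.

Choose a prime $q$ so large that $\theta:=\lceil\sqrt q\rceil$ satisfies $\theta!\ge q^3$ and $(\theta+4)/q\le\gamma$. Let $D:=32q^9$, and let $m$ be a large multiple of $D$. Take disjoint sets $X_i$, for $i\in\mathbb F_q$, of $m/D$ *variables* each. Choose $D$-to-one maps $v_i:[m]\to X_i$ and a vector $b\in(\mathbb F_q^q)^m$ uniformly and independently. We say that $j\in[m]$ *involves* the $q$ variables $v_i(j)$.

A *point* is a pair consisting of a variable and an element of $\mathbb F_q$. For $\beta\in(\mathbb F_q^q)^m$, the *line* $(j,a,c)\in[m]\times\mathbb F_q^2$ contains the points
$$\big(v_i(j),\ a+ci+\beta_{j,i}\big)\qquad(i\in\mathbb F_q).$$
In this section, $G(\beta)$ is the bipartite incidence graph with one vertex for each line and $D$ *copies* of each point. It is regular of degree $d:=Dq$ and has order $n=2q^2m$.

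**Lemma 5.2.** *There is $\mu=\mu(q)>0$ such that the following hold with probability tending to $1$ as $m\to\infty$.*

1. *Every $J\subseteq[m]$ with $|J|\le\mu m$ involves at least $(q-5/4)|J|$ variables.*
2. *For every set $S$ of $qm/D$ points, at most $2m/q$ lines of $G(b)$ contain $\theta$ or more points of $S$.*

*Proof.* For (1), let $|J|=s\le m/(2D)$ and expose the $qs$ variables of $J$ one at a time. Each repeats an earlier one with conditional probability at most $2sD/m$. So some set of size $s$ violates (1) with probability at most
$$(em/s)^s\,2^{qs}\,(2sD/m)^{5s/4}=\big(C(s/m)^{1/4}\big)^s,$$
where $C$ depends only on $q$. Choose $\mu\le1/(2D)$ with $C\mu^{1/4}\le1/2$. Then the sum over $1\le s\le\mu m$ tends to $0$.

For (2), fix $S$. The points of a given line are independent and uniform in the sets $X_i\times\mathbb F_q$, each of size $qm/D$. Their probabilities of lying in $S$ therefore sum to $1$. Hence at least $\theta$ of them lie in $S$ with probability at most $1/\theta!\le q^{-3}$, and the expected number of such lines is at most $m/q$.

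Generate each $v_i$ from a random permutation of $[m]$. A transposition in one permutation, or a change of one $b_j$, changes the number of such lines by at most $2q^2$. By Azuma's inequality with $(q+1)m$ exposure steps, this number exceeds $2m/q$ with probability at most $\exp(-m/(16q^7))$. A union bound over the at most $2^{q^2m/D}\le\exp(m/(32q^7))$ sets $S$ finishes the proof. ∎

*Proof of Theorem 5.1.* Fix an outcome satisfying Lemma 5.2, with $\mu m\ge3$.

**Indistinguishability.** Let $Z$ be the group of all vectors of the form $z_{j,i}=f(v_i(j))-a_j-c_ji$, where $f$ assigns elements of $\mathbb F_q$ to the variables and $a_j,c_j\in\mathbb F_q$. The maps
$$(x,a)\mapsto(x,a+f(x)),\qquad(j,a,c)\mapsto(j,a+a_j,c+c_j)$$
give an isomorphism from $G(\beta)$ to $G(\beta+z)$.

We show by induction that $b$ agrees with an element of $Z$ on every $J$ with $|J|\le\mu m$. If $J\neq\emptyset$, then some $j\in J$ shares at most two variables with the rest of $J$, since otherwise $J$ would involve at most $(q-3/2)|J|$ variables. Take a solution for $J\setminus\{j\}$. Choose $a_j,c_j$ to match $b_j$ at the shared variables, and then choose $f$ on the other variables of $j$ to match the remaining entries. Lemma 3.3, with $\Gamma=\mathbb F_q^q$ and $r=D$, now shows that $G(0)$ and $G(b)$ are $\mu m/D$-indistinguishable.

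**Distance.** We need two observations about $G(b)$.

First, two distinct points lie on at most two common lines. Each $j$ contributes at most one such line, and three indices sharing two variables would involve at most $3q-4$ variables, contrary to Lemma 5.2(1).

Second, the number of edges between a set $L$ of lines and at most $Dp$ copies is at most $D$ times the largest number of incidences between $L$ and $p$ points. Indeed, it is optimal to take all copies of the $p$ points that lie on most lines of $L$.

Fix a bijection from $G(0)$ to $G(b)$. Call a preserved edge *straight* if its line is mapped to a line, and *reversed* otherwise.

To count straight edges, partition the edges of $G(0)$ according to the pair $(a,c)$ of their line. Each part has $qDm$ edges. They join $m$ lines to the copies of the $qm/D$ points $(x,a+ci)$ with $i\in\mathbb F_q$ and $x\in X_i$. By the second observation and Lemma 5.2(2), at most $D(\theta m+q\cdot2m/q)$ of them are straight. This is a $(\theta+2)/q$-fraction.

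To count reversed edges, partition the edges of $G(0)$ according to their point. Each part has $D^2q$ edges, joining $D$ copies to $Dq$ lines. Its reversed edges are mapped to edges between at most $D$ lines and at most $Dq$ copies. Since $t\le1+\binom t2$, the first observation shows that $D$ lines and $q$ points have at most $D+2\binom q2\le2D$ incidences. So at most $2D^2$ edges of the part are reversed, which is a $2/q$-fraction.

In total, at most a $(\theta+4)/q\le\gamma$ fraction of the edges is preserved. ∎

## 6 Identifying graphs without local symmetry

A *Schreier graph* of rank $k$ is a finite set with $k$ permutations $\sigma_1,\dots,\sigma_k$, and a query returns a value $\sigma_ix$ (cf. Becker, Lubotzky and Mosheiff, 2021). Properly edge-coloured graphs are the case in which all $\sigma_i$ are involutions. Two Schreier graphs of order $n$ are *$\epsilon$-close* if some bijection $\varphi$ satisfies $\varphi(\sigma_ix)=\sigma_i\varphi(x)$ for all but at most $\epsilon kn$ pairs $(x,i)$. They are *isomorphic* if they are $0$-close.

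**Theorem 6.1.** *There is a constant $C$ with the following property. Let $h\ge1$ and $\epsilon\in(0,1)$, and let $\mathcal H$ be a set of at most $2^h$ Schreier graphs of rank $k$ and order $n\ge2$. There is an algorithm that makes*
$$O\big(\sqrt{nh}\,(k\log n/\epsilon)^C\big)$$
*queries to an arbitrary Schreier graph $G$ of the same rank and order, and returns a subset of $\mathcal H$. With probability at least $2/3$, every returned graph is $\epsilon$-close to $G$, and the subset is non-empty if $G$ is isomorphic to a member of $\mathcal H$.*

The algorithm runs the same random walks from a vertex of $G$ and a vertex of a candidate $H$. If the same pairs of walks collide in both graphs, then the endpoints define an approximate isomorphism between a region of $G$ and a region of $H$ (Lemmas 6.3 and 6.4). The algorithm also checks that these regions cover $H$ evenly (Lemma 6.5). Large regions need many walks but few starting vertices, and small regions need the opposite. We begin by showing that an even cover by overlapping regions can be turned into one bijection.

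### 6.1 Combining partial isomorphisms

The permutations act on $V(G)\times V(H)$ coordinatewise. For a function $\lambda\ge0$ on this set, its *boundary* is
$$\partial\lambda:=\sum_{i=1}^k\sum_z|\lambda(\sigma_iz)-\lambda(z)|.$$
For a set $F$ of pairs, $\partial F:=\partial\mathbf 1_F$ equals the number of *exits* of $F$. An exit is a pair $(z,\sigma)$ such that $z\in F$, $\sigma$ is one of the $2k$ letters $\sigma_i^{\pm1}$, and $\sigma z\notin F$.

A *matching* is a set of pairs in which no vertex occurs twice. Given a family of functions, the *load* $\ell(x)$ of a vertex $x$ of $G$ or $H$ is the sum of all their values on pairs containing $x$. The *mass* of the family is the sum of all their values.

**Lemma 6.2.** *Let $t:=\lceil8\ln(4/\epsilon)\rceil$ and $\xi:=\epsilon4^{-t-1}$. Suppose that there is a finite family of functions $\lambda\ge0$, each supported on a matching, such that*
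$$\sum_{x\in V(G)}(\ell(x)-1)_+,\qquad\sum_{y\in V(H)}|\ell(y)-1|,\qquad\sum_\lambda\partial\lambda$$
*are all at most $\xi n$. Then $G$ and $H$ are $\epsilon$-close.*

*Proof.* **Normalising.** Multiply every $\lambda(x,y)$ by $a(x):=1/\max(1,\ell(x))$. The total boundary increases by at most
$$\sum_{i,x}\ell(x)\,|a(\sigma_ix)-a(x)|\le\sum_{i,x}|\ell(\sigma_ix)-\ell(x)|\le\sum_\lambda\partial\lambda .$$
Next do the same on the side of $H$. Then decompose each function into its level sets, which preserves loads and total boundary. We obtain matchings $F_i$ with weights $c_i>0$ such that all loads are at most $1$ and
$$\sum_ic_i|F_i|\ge(1-3\xi)n,\qquad\sum_ic_i\,\partial F_i\le4\xi n.$$
From now on, $\ell$ denotes the load of this family.

**Augmenting.** Let $M$ be any matching, and call the vertices it does not cover *free*. For a sequence $I=(i_1,\dots,i_r)$, an *$I$-walk* is a sequence $x_0,y_1,x_1,\dots,x_{r-1},y_r$ such that

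- $x_0$ and $y_r$ are free,
- $(x_{e-1},y_e)\in F_{i_e}$ for $1\le e\le r$, and
- $(x_e,y_e)\in M$ for $1\le e<r$.

Its weight is $c_I:=c_{i_1}\cdots c_{i_r}$. The pairs $(x_0,y_r)$ of all $I$-walks form a matching $F_I$ between free vertices.

The weights are probabilities in the following process. At $x\in V(G)$, follow each $F_i$ covering $x$ with probability $c_i$, and die with probability $1-\ell(x)$. Stop if the vertex reached is free, and otherwise return to $G$ along $M$. The process can equally be run backwards. Hence the final segments of walks starting at a given vertex have total weight at most $1$, and so do the initial segments ending at a given vertex. This has three consequences.

(a) The weighted family $(F_I,c_I)$ has all loads at most $1$.

(b) Its mass is at least $n-|M|-3\xi n$. To see this, start the process once from every free vertex of $G$. The expected total number of visits to each $x$ is at most $1$. So all runs terminate almost surely, and the expected number that die is at most $\sum_x(1-\ell(x))\le3\xi n$.

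(c) We have $\sum_Ic_I\,\partial F_I\le4\xi n+3\,\partial M$. If $((x_0,y_r),\sigma)$ is an exit of $F_I$, then the image of the walk under $\sigma$ is not an $I$-walk. So a step of the walk gives an exit of some $F_i$ or of $M$, or one of $\sigma x_0,\sigma y_r$ is not free. The walks through a given pair of $F_i$ have total weight at most $c_i$, and those through a given pair of $M$ have total weight at most $1$. The steps therefore contribute at most $4\xi n+\partial M$. If $\sigma x_0$ is not free, then the pair of $M$ covering it forms an exit with $\sigma^{-1}$, and this exit determines $x_0$ and $\sigma$. By (a), this case contributes at most $\partial M$. The same holds for $\sigma y_r$.

**Selecting.** Select each non-empty $F_I$ independently with probability $c_I/4$. By (a), almost surely finitely many are selected. Keep a pair of a selected matching if no other selected matching covers either of its vertices, and let $M^+$ be the set of kept pairs. By (a), a pair of a selected matching is kept with probability at least $1/2$. So (b) gives
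$$\mathbb E|M^+|\ge(n-|M|-3\xi n)/8.$$

Consider an exit $((x,y),\sigma)$ of $M^+$, with $(x,y)$ kept from $F_I$. Either it is an exit of $F_I$, or another selected matching covers $\sigma x$ or $\sigma y$. That matching covers neither $x$ nor $y$, so it has a corresponding exit with letter $\sigma^{-1}$. Each exit of a selected matching is charged at most three times in this way. By (c),
$$\mathbb E\,\partial(M\cup M^+)\le\partial M+\tfrac34(4\xi n+3\,\partial M)\le4\,\partial M+3\xi n.$$

Start with $M=\emptyset$ and replace $M$ by $M\cup M^+$ a total of $t$ times. Then
$$\mathbb E(n-|M|)\le\big((7/8)^t+3\xi\big)n,\qquad\mathbb E\,\partial M\le4^t\xi n.$$
So some outcome has $n-|M|+\partial M\le\epsilon n$. Any bijection extending this $M$ fails at no more than $k(n-|M|)+\partial M\le\epsilon kn$ pairs $(x,i)$. ∎

### 6.2 Obtaining partial isomorphisms from collisions

For the rest of the section, let
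$$J:=\lceil2\log_2n\rceil,\qquad\eta:=\frac{\xi}{10^9kJ},\qquad T:=\lceil8(k+1)\eta^{-2}\ln n\rceil .$$
Both $1/\eta$ and $T$ are bounded by polynomials in $k\log n/\epsilon$.

A *random word* $w$ has length uniform in $\{0,\dots,T-1\}$ and independent uniform letters from $\sigma_0:=\mathrm{id},\sigma_1,\dots,\sigma_k$. For $u\in V(G)$ and $v\in V(H)$, let $P_u$, $Q_v$ and $\nu_{uv}$ be the distributions of $wu$, $wv$ and $(wu,wv)$. Words act as permutations, so
$$\sum_uP_u(x)=\sum_vQ_v(y)=1\qquad\text{for all }x,y.\tag{2}$$
Define
$$g_{uv}(x,y):=\big(3\nu_{uv}(x,y)-P_u(x)-Q_v(y)\big)_+ .$$

**Lemma 6.3.** *The function $g_{uv}$ is supported on a matching, $g_{uv}(x,y)\le\min(P_u(x),Q_v(y))$, and $\partial g_{uv}\le7k\eta$.*

*Proof.* We omit the subscripts. Since $\nu(x,y)\le\min(P(x),Q(y))$, we have $g\le\nu$. If $g(x,y)>0$, then $\nu(x,y)$ exceeds both $P(x)/2$ and $Q(y)/2$. Hence the support is a matching.

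For the boundary we use an entropy argument in the style of Kaimanovich and Vershik (1983). Let $\rho_e$ be the distribution of the pair after $e$ random letters. Then $\rho_{e+1}$ is the average of the images $\sigma_i\rho_e$, which all have the same entropy. So the entropy increment $\Delta_e$ from $\rho_e$ to $\rho_{e+1}$ is the average of the relative entropies of the $\sigma_i\rho_e$ with respect to $\rho_{e+1}$. Pinsker's inequality, applied to the letters $\sigma_0$ and $\sigma_i$, gives
$$\|\sigma_i\rho_e-\rho_e\|_1^2\le4(k+1)\Delta_e.$$
The increments sum to at most $2\ln n$. Averaging over $e<T$ yields $\|\sigma_i\nu-\nu\|_1\le\eta$, and the same bound follows for the marginals $P$ and $Q$.

The sum $\sum_z|g(\sigma_iz)-g(z)|$ has non-zero terms only on a union of two matchings, in which every vertex occurs at most twice. It is therefore at most $3\eta+2\eta+2\eta$. ∎

**Lemma 6.4.** *Let $Y\subseteq V(H)$ satisfy $|Y|\le s$ and*
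$$\sum_{y\in Y}\Big(Q_v(y)-\sum_xg_{uv}(x,y)\Big)>\eta.\tag{3}$$
*Draw independent pairs from $\nu_{uv}$, where the number of pairs is Poisson with mean $q$. The probability that they form a matching is at most $\exp\big(-(q\eta)^2/(192(s+q))\big)$.*

*Proof.* Let $x(y)$ maximise $\nu(\cdot,y)$, let $y(x)$ maximise $\nu(x,\cdot)$, and let $X:=\{x(y):y\in Y\}$. Put
$$a_y:=Q(y)-\nu(x(y),y),\qquad a'_x:=P(x)-\nu(x,y(x)).$$
If $y(x(y))=y$, then the term of $y$ in (3) is at most $2a_y+a'_{x(y)}$, and these $y$ have distinct $x(y)$. For every other $y\in Y$, the term is at most $a_y+\nu(x(y),y)$, and these values $\nu(x(y),y)$ sum to at most $\sum_{x\in X}a'_x$. Hence
$$2\sum_{y\in Y}a_y+2\sum_{x\in X}a'_x>\eta.$$
Since $|X|\le s$, we may assume by symmetry that $\sum_{y\in Y}a_y>\eta/4$.

For each $y\in Y$, split the pairs $(x,y)$ greedily into two classes whose masses differ by at most $\nu(x(y),y)$. Both classes have mass at least $a_y/2$. A sample that meets both classes is not a matching, and the numbers of samples in all classes are independent Poisson variables. With $\mu_y:=qa_y/2$, the probability of missing one of the two classes of $y$ is at most
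$$1-(1-e^{-\mu_y})^2\le\exp\Big(-\frac{\mu_y^2}{3(1+\mu_y)}\Big).$$
For $\mu_y\le2$ this follows from $1-e^{-\mu}\ge\mu/(1+\mu)$. For $\mu_y\ge2$ the left side is at most $2e^{-\mu_y}\le e^{-\mu_y/3}$. Finally, $q\eta/8\le\sum_y\mu_y\le q$, so the Cauchy–Schwarz inequality gives $\sum_y\mu_y^2/(1+\mu_y)\ge(q\eta/8)^2/(s+q)$. ∎

### 6.3 Checking that the cover is even

Let $1\le s\le n$. A vector in $\mathbb R^n$ is *$s$-flat* if its entries lie in $[0,1/s]$ and sum to at most $1$. We need to test the mean of a random flat vector, with an error small enough for a union bound over $\mathcal H$. For $s=1$, the dependence on $n$ and $h$ below is that found by Diakonikolas et al. (2018) for identity testing of distributions.

**Lemma 6.5.** *Let $p^0\in[0,1/n]^n$ be known, and let $m:=\lceil\eta^{-8}(h+\sqrt{nh/s})\rceil$. There is a test that takes $2m$ independent samples of a random $s$-flat vector with unknown mean $p$ and has the following properties.*

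1. *It rejects with probability at most $200(\eta+n\eta^{-2}\|p-p^0\|_2^2)$.*
2. *If $\|p-p^0\|_1>\eta$, then it accepts with probability at most $\eta2^{-h}$.*

*Proof.* Let $A$ and $A'$ be the averages of two batches of $m$ samples, and let $\tau:=\eta^2/100$. The test accepts if
$$Z:=\langle A-p^0,A'-p^0\rangle\le\tau/n.$$
Below, $a$ and $a'$ denote fresh independent samples.

For (1), let $D:=\|p-p^0\|_2^2$, let $\Sigma$ be the covariance matrix of $a$, and let $\kappa:=\|\Sigma\|_F/m$, where $\|\cdot\|_F$ is the Frobenius norm. Then
$$\mathbb EZ^2=D^2+\tfrac2m(p-p^0)^T\Sigma(p-p^0)+\kappa^2\le(D+\kappa)^2.$$
We have $\|\Sigma\|_F^2\le\mathbb E\langle a,a'\rangle^2\le\|p\|_2^2/s$ and $\|p\|_2\le\sqrt D+n^{-1/2}$. Since $m\ge\eta^{-3}\sqrt{n/s}$, it follows that $\kappa\le D+2\eta^3/n$. Markov's inequality for $|Z|$ gives (1).

For (2), let a tilde denote multiplication of each coordinate $y$ by $\min(1,3/(np(y)))$, so that $\tilde p=\min(p,3/n)$. In coordinates with $p\le3/n$, the expression $\tilde pp-2pp^0+(p^0)^2$ equals $(p-p^0)^2$. In the other coordinates it is at least $|p-p^0|/n$. One of these two sets of coordinates contributes more than $\eta/2$ to $\|p-p^0\|_1$. Hence
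$$\langle\tilde p,p\rangle-2\langle p,p^0\rangle+\|p^0\|_2^2\ge\frac{\eta^2}{4n}=\frac{25\tau}n.\tag{4}$$

Since $\langle a,p^0\rangle\in[0,1/n]$, Hoeffding's inequality shows that each of $\langle A,p^0\rangle$ and $\langle A',p^0\rangle$ exceeds $\langle p,p^0\rangle+\tau/n$ with probability at most $e^{-2m\tau^2}$.

It remains to bound $\langle A,A'\rangle$ from below. The variable $X:=\langle\tilde A,a'\rangle$ has mean $\langle\tilde p,p\rangle$, and
$$\mathbb EX^2\le\mathbb E\langle\tilde p,a'\rangle^2+\frac1m\mathbb E\langle\tilde a,a'\rangle^2\le\frac9{n^2}+\frac3{msn}.$$
Put $L:=9\tau^{-1}(1/n+1/(ms))$ and $\Phi:=\mathbb E_{a'}\min(X,L)$, which is a function of the first batch. Then
$$\mathbb E\Phi\ge\mathbb EX-\mathbb EX^2/L\ge\langle\tilde p,p\rangle-\tau/n.$$
As $\langle\tilde a,p\rangle=\langle a,\tilde p\rangle\le3/n$, we have $\Phi\le3/n$, and replacing one sample changes $\Phi$ by at most $3/(mn)$. By McDiarmid's inequality, $\Phi\ge\langle\tilde p,p\rangle-2\tau/n$ except with probability $e^{-2m\tau^2/9}$.

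Given the first batch, $\langle A,A'\rangle$ is at least an average of $m$ independent variables in $[0,L]$ with mean $\Phi$. By Chernoff's bound, it is at least $\Phi-\tau/n$ except with probability
$$\exp\Big(-\frac{m\tau^2}{6nL}\Big)\le\exp\Big(-\frac{\tau^3}{108}\min\Big(m,\frac{m^2s}n\Big)\Big).$$

Since $\eta\le10^{-9}$, each of the four failure probabilities is at most $e^{-h/\eta}\le\eta2^{-h}/4$. If no failure occurs, then (4) gives $Z\ge20\tau/n$, and the test rejects. ∎

### 6.4 The algorithm

*Proof of Theorem 6.1.* If $n<\max(h,1/\eta)$, we read all of $G$. Otherwise we split probabilities into scales, as in the bucketing method of Batu et al. (2001). For $j\in[J]$, let
$$\chi_j(p):=\min\big((p-2^{-j})_+,\,2^{-j}\big).$$
These functions are non-decreasing and $1$-Lipschitz, and $\sum_j\chi_j(p)=(p-2^{-J})_+$ on $[0,1]$. We apply them to vectors coordinatewise. At scale $j$ we use
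$$s:=\min(2^j,n),\qquad N:=\lceil\eta^{-3}n/s\rceil,\qquad q:=\eta^{-5}\big(\sqrt s+s\sqrt{h/n}\big),$$
and $m$ as in Lemma 6.5. The vectors $\chi_j(P_u)$ and $\chi_j(Q_v)$ are $s$-flat. At every scale, the algorithm does the following.

1. For each $i\in[N]$, independently choose a uniform vertex $u_i\in V(G)$ and a list $W_i$ of independent random words. The number of words is Poisson with mean $q$. We call these choices the *pool*. This step makes no queries.
2. Sample $2m$ independent uniform indices from $[N]$. For each distinct sampled index $i$, compute $wu_i$ for all $w\in W_i$.
3. For each $H\in\mathcal H$, say that $v\in V(H)$ *fits* $i$ if $\{(wu_i,wv):w\in W_i\}$ is a matching. For each of the $2m$ samples, choose a fitting $v$ uniformly and independently, and form the vector $\chi_j(Q_v)$. If no vertex fits, use the zero vector. Apply Lemma 6.5 to these vectors, with $p^0_j:=\frac1n\sum_v\chi_j(Q_v)$. By (2), $p_j^0\in[0,1/n]^n$.

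The algorithm returns the graphs $H$ that are accepted at all scales. For fixed $H$ and a fixed pool, the vectors in Step 3 are independent and identically distributed. We denote their mean by $p_j$.

**Number of queries.** Only Step 2 makes queries, and their expected number is at most $\min(2m,N)\,qT$. If $hs\le n$, then $mq=O(\eta^{-13}\sqrt{nh})$. If $hs>n$, then $Nq=O(\eta^{-8}\sqrt{nh})$. We abort if the total over all scales exceeds twenty times the resulting bound. This happens with probability at most $1/20$.

**An isomorphic graph is returned.** Suppose that $G\cong H$, and identify the two graphs. For fixed $W_i$, call two vertices equivalent if the same pairs of words collide at both. The vertices that fit $i$ form the equivalence class of $u_i$. Since $u_i$ is uniform, a uniform member of its class is also uniform.

Hence $p_j$ is an average of $N$ independent $s$-flat vectors with mean $p_j^0$, and
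$$\mathbb E\|p_j-p_j^0\|_2^2\le\frac1{sN}\le\frac{\eta^3}n.$$
By Lemma 6.5(1), $H$ is rejected at some scale with probability at most $400J\eta$.

**All returned graphs are close to $G$.** We exclude three unlikely events. First, consider the vector
$$\ell^*:=\sum_j\frac nN\sum_{i\in[N]}\chi_j(P_{u_i}),$$
where $N$ and the $u_i$ depend on $j$. By (2), its mean is at most $1$ in every coordinate. The variance bound above and the Cauchy–Schwarz inequality give $\mathbb E\|\ell^*-\mathbb E\ell^*\|_1\le J\eta n$. So, except with probability $1/10$,
$$\sum_x(\ell^*(x)-1)_+\le10J\eta n.\tag{5}$$
This event does not involve $\mathcal H$.

Second, fix $H$ and $j$. Call $i$ *misleading* if some $v$ fits $i$ although (3) holds for $u=u_i$ and $Y=\{y:Q_v(y)>2^{-j}\}$. This set has at most $s$ elements. Since $h\le n$, we have $\min(q,q^2/s)\ge\eta^{-5}(1+sh/n)$. By Lemma 6.4 and a union bound over $v$, each index is misleading with probability at most $\exp(-\eta^{-2}(1+sh/n))$, independently of the others. Therefore more than $\eta N$ indices are misleading with probability at most
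$$2^N\exp\big(-(N+h)/\eta\big)\le\eta2^{-h}.$$

Third, for fixed $H$ and $j$, the probability that the test accepts although $\|p_j-p_j^0\|_1>\eta$ is at most $\eta2^{-h}$.

Over all $H$ and $j$, these events have total probability at most $1/10+2J\eta$. Assume that none occurs, and let $H$ be returned. For every scale $j$, every $i\in[N]$ and every $v$ that fits $i$, take the function
$$\lambda_{j,i,v}:=\frac n{Nf_i}\,\chi_j(g_{u_iv}),$$
where $f_i$ is the number of vertices that fit $i$. We verify the hypotheses of Lemma 6.2.

By Lemma 6.3, these functions are supported on matchings, their total boundary is at most $7kJ\eta n$, and their load on $G$ is at most $\ell^*$. So (5) controls the excess load on $G$.

For the load on $H$, note that $\sum_x\chi_j(g_{u_iv}(x,y))=\chi_j(\sum_xg_{u_iv}(x,y))$, because at most one term is non-zero. If $i$ is not misleading, this vector is within $\ell_1$-distance $\eta$ of $\chi_j(Q_v)$, since both vanish outside $Y$. It is always within distance $1$. Averaging over the pool shows that the load on $H$ is within distance $2J\eta n$ of $n\sum_jp_j$, and hence within $3J\eta n$ of $n\sum_jp_j^0$. By (2) and the choice of $J$, every coordinate of the last vector lies in $[1-1/n,1]$. Thus
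$$\sum_y|\ell(y)-1|\le3J\eta n+1\le4J\eta n.$$

All three quantities in Lemma 6.2 are at most $\xi n$, so $G$ is $\epsilon$-close to $H$. The total failure probability is at most $1/20+1/10+402J\eta<1/3$. ∎

## 7 Application to property testing

A *property* is an isomorphism-closed class $\mathcal P\subseteq\mathcal C_d$. An *$\epsilon$-tester* for $\mathcal P$ receives $n$ and query access to $G\in\mathcal C_d$. With probability at least $2/3$, it accepts if $G\in\mathcal P$ and rejects if $G$ is $\epsilon$-far from $\mathcal P$. Only queries are counted.

**Corollary 7.1.**

1. *For $d=3$ there are $\epsilon,\delta>0$ and an explicit infinite family of graphs $G$ such that $\epsilon$-testing isomorphism to $G$ requires more than $\delta n$ queries. The same bound holds for every property that contains $G$ and consists of Hamiltonian graphs.*
2. *For every $\epsilon\in(0,1)$ there are $d$, $\delta>0$ and infinitely many $d$-regular graphs $G$ such that $\epsilon$-testing isomorphism to $G$ requires more than $\delta n$ queries.*

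*Both bounds also hold for testing isomorphism of two input graphs.*

*Proof.* Take $G:=G(0)$ and $H:=G(b)$ from Theorem 4.1, or from Theorem 5.1 with $\gamma<1-\epsilon$. A tester must accept $\pi G$ with probability at least $2/3$ and $\pi H$ with probability at most $1/3$. By Lemma 3.2, it needs more than $\delta n$ queries. For two inputs, fix the first to be $G$. ∎

The degree bound $3$ is optimal, because $\mathcal C_2$ is hyperfinite. The bounds extend to quantum testers, with $\delta/2$ in place of $\delta$. Indeed, the acceptance probability after $K$ quantum queries is a linear combination of functions of at most $2K$ adjacency lists (Beals et al., 2001). Apers et al. (2024) use this fact for $3$-colourability.

Call a graph *$r$-rigid* if, for every vertex $v$, every automorphism of the ball of radius $r$ around $v$ that fixes $v$ also fixes all neighbours of $v$. A class is *locally rigid* if its members are $r$-rigid for a common constant $r\ge1$.

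**Corollary 7.2.** *Let $\mathcal P\subseteq\mathcal C_d$ consist of $r$-rigid graphs and have at most $2^h$ isomorphism types of order $n$, where $h\ge1$. Then $\mathcal P$ has an $\epsilon$-tester with $\sqrt{nh}\,(d^r\log n/\epsilon)^{O(1)}$ queries. The input need not be rigid.*

*Proof.* For $G\in\mathcal C_d$, order the neighbours $w$ of each vertex $v$ by the isomorphism type of the $r$-ball around $v$ with $v$ and $w$ marked. Break ties by vertex number. Define a Schreier graph $S(G)$ on $V(G)\times[d]$ as follows. The permutation $\sigma_1$ shifts the second coordinate cyclically. The permutation $\sigma_2$ exchanges $(v,i)$ and $(w,i')$ if $w$ is the $i$-th neighbour of $v$ and $v$ is the $i'$-th neighbour of $w$, and it fixes all other pairs.

A query to $S(G)$ costs $d^{O(r)}$ queries to $G$. An $r$-rigid graph has no ties, so $G\cong H\in\mathcal P$ implies $S(G)\cong S(H)$.

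Conversely, let $\varphi$ witness that $S(G)$ and $S(H)$ are $\epsilon'$-close. For all but at most $2\epsilon'dn$ vertices $v$, the map $\varphi$ commutes with both permutations on $\{v\}\times[d]$. It then maps this set onto some $\{\psi(v)\}\times[d]$. On these vertices, $\psi$ is injective and preserves adjacency and non-adjacency. Hence at most $4\epsilon'd^2n$ modifications make $G$ and $H$ isomorphic.

Now apply Theorem 6.1 with $\epsilon':=\epsilon/(4d)$ to the graphs $S(H)$, one for each isomorphism type of order $n$ in $\mathcal P$. Accept if some graph is returned. ∎

**Note 7.3.** Up to logarithmic factors, Theorem 6.1 is optimal at both ends of its range.

For $h=1$, consider graphs with components of polylogarithmic size. Their adjacency lists can be ordered by reading a whole component and mapping it to a fixed representative of its isomorphism type. The construction of $S(G)$ then transfers the $\tilde\Omega(\sqrt n)$ bound of Goldreich (2019) to Schreier graphs.

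For linear $h$, take the Schreier graphs given by all orderings of the adjacency lists of $G(0)$ from Theorem 4.1. They have at most $6^n$ isomorphism types, and testing membership among them requires $\Omega(n)$ queries by Corollary 7.1.
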